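\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\bS}{\mathbf S}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fL}{\mathfrak L}
\newcommand{\ul}[1]{[\![#1]\!]}

\title{The refined stability condition and the small-viscosity limit\\
for weakly stable shock fronts}
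\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the refined stability condition of Zumbrun and Serre governs the small-viscosity limit for curved, weakly stable shock fronts. The results hold in every dimension $d\ge2$, at any amplitude, for a class of systems containing the compressible Navier--Stokes equations. Suppose that the frozen planar profiles are spectrally stable and satisfy the strict refined condition. Then, on any compact time interval on which it is smooth, the inviscid shock is a limit of viscous solutions. These have an expansion to all orders in the viscosity $\e$, and are stable under perturbations of size a power of $\e$. If instead the refined condition is strictly violated at one point of the front, perturbations of size $\e^N$ grow to order one in time $O(\e|\log\e|)$. The existing theory of curved viscous shocks assumes the uniform Evans condition, which fails for every weakly stable shock, and in particular throughout the D'yakov--Kontorovich regime of gas dynamics.
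\end{abstract}

\section{Introduction}

Between the uniformly stable shocks of Majda \cite{M} and the violently unstable ones lies an open set of \emph{weakly stable} shocks, whose Lopatinski determinant vanishes at a neutral frequency \cite{BRSZ}. In gas dynamics this is the regime of D'yakov and Kontorovich \cite{D,Ko}, in which a rippled front emits sound without damping. Zumbrun and Serre \cite{ZS} identified the first viscous correction to the neutral mode, a coefficient $\beta$, and showed that $\re\beta\ge0$ is necessary for stability. Zumbrun \cite{Z3} showed for a semilinear model that a change of sign of $\re\beta$ generically produces cellular Hopf bifurcations of a planar shock in a wide duct.

A wide duct at fixed viscosity is a fixed duct at small viscosity. One is thus led to ask which weakly stable fronts, planar or not, are small-viscosity limits with a stable internal layer. The theory of curved viscous shocks of Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ1,GMWZ2} does not apply, since its basic hypothesis implies Majda's uniform condition. In this paper we answer the question, apart from borderline cases. The layer is stable when the frozen profiles have no nonzero neutral or growing modes and $\re\beta>0$. It is unstable when one of them has a growing mode, as happens if $\re\beta<0$.

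\subsection{Equations and assumptions}

On the periodic duct $(y,x_d)\in\mathbb T^{d-1}\times\R$, $d\ge2$, consider
\begin{equation}\label{sys}
\D_tf_0(u)+\sum_{j=1}^d\D_jf_j(u)=\e\sum_{j,k=1}^d\D_j\big(B_{jk}(u)\D_ku\big),
\end{equation}
with smooth coefficients on an open subset of $\R^n$. Put $A_j=df_j$ and split $u=(u^I,u^{II})\in\R^{n-r}\times\R^r$, where $r=n$ or $r=n-1$.

\medskip
(H0) $B_{jk}=\diag(0,b_{jk})$. There is a smooth lower block triangular $S(u)$ such that all $SA_j$ are symmetric, $SA_0$ is block diagonal and positive definite, and $\re\sum\xi_j\xi_kS^{22}b_{jk}>0$ for $\xi\ne0$. If $r<n$, then $\sum\xi_j(SA_j)^{21}\ne0$ for $\xi\neq0$.

\medskip
This covers symmetrizable systems with Laplacian viscosity ($r=n$). It also covers the isentropic and full Navier--Stokes equations with any thermodynamically stable equation of state ($u^I$ is the density).

We are given a shock solution $U^0$ of \eqref{sys} with $\e=0$, on an open time interval containing $[0,T]$. It has a smooth front $x_d=\psi^0(q)$, where $q=(t,y)$, is smooth up to the front on either side, and is constant for large $\pm x_d$. In the variables $(q,x)$, $x=x_d-\psi(q)$, equation \eqref{sys} keeps its form and (H0). The flux $f_d$ is replaced by $f_d-\psi_tf_0-\sum_{j<d}\psi_{y_j}f_j$, and the $B_{jk}$ now depend on $\nabla_y\psi$. We work in these variables, without change of notation, and write the equation as $\cN_\e(u,\nabla\psi)=0$. Let $U^0_\pm$ be the restrictions of $U^0$ to $\pm x\ge0$. At each point $q$ of the front we assume:

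\medskip
(H1) The eigenvalues of $A_0^{-1}\sum\xi_jA_j$, $\xi\ne0$, have constant multiplicity near the states $U^0_\pm(q,0)$.

(H2) The shock is of Lax type: $A_d(U_\pm^0(q,0))$ are invertible, and there are $n-1$ outgoing characteristics.

(H3) There is a profile $\bar u(q,z)$, smooth in $(q,z)$, with
$f_d(\bar u)-B_{dd}(\bar u)\bar u'=f_d(U^0_\pm(q,0))$,
converging exponentially, with all derivatives, to $U_\pm^0(q,0)$ as $z\to\pm\infty$. If $r<n$, then $A_d^{11}(\bar u)\ne0$ on $[-\infty,\infty]$. The profile is transverse.

\medskip
Transversality refers to the operator
$\fL v=A_d(\bar u)v-B_{dd}(\bar u)v'-(dB_{dd}(\bar u)v)\bar u'$.
After elimination of $v^I$, the equation $\fL v=0$ is an $r\times r$ system. We require that its limits be hyperbolic, that the stable dimension at $+\infty$ and the unstable dimension at $-\infty$ add up to $r+1$, and that its only decaying solutions be the multiples of $\bar u'$. Then $\fL$ is onto on smooth, exponentially decaying functions.

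\subsection{Stability conditions}

Freeze $U_\pm^0$ and $\nabla\psi^0$ at $q$. For $\xi\in\R^{d-1}$ put
\[
\mathcal H_\pm(\lambda,\xi)=-\Big(\lambda A_0+i\sum_{j<d}\xi_jA_j\Big)A_d^{-1}\Big|_{U_\pm^0},
\qquad b(\lambda,\xi)=\lambda[f_0]+i\sum_{j<d}\xi_j[f_j].
\]
The \emph{Lopatinski determinant} $\Delta(q,\lambda,\xi)$ is the determinant of $b$ together with bases of the stable subspace of $\mathcal H_+$ and the unstable subspace of $\mathcal H_-$. These subspaces extend continuously from $\re\lambda>0$ to $\re\lambda\ge0$, $(\lambda,\xi)\ne0$.

Let $L_q(\lambda,\xi)$ be the linearization about $\bar u(q,\cdot)$, at unit viscosity, acting on modes $e^{\lambda t+i\xi\cdot y}v(z)$. We call $\lambda$ an \emph{eigenvalue} if $L_q(\lambda,\xi)$ has a kernel in $L^2$. The \emph{Evans function} is the Wronskian of the solutions decaying at $\pm\infty$. Our first two conditions, imposed for every $q$, are:

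\medskip
(D1) There is no eigenvalue with $\re\lambda\ge0$, $(\lambda,\xi)\ne0$.

(D2) Every zero of $\Delta$ with $\re\lambda\ge0$, $(\lambda,\xi)\ne0$, has $\lambda=i\tau_*$ imaginary, $\xi\ne0$, and $\D_\lambda\Delta\ne0$. At such a zero, $\mathcal H_\pm$ are diagonalizable with imaginary spectrum.

\medskip
If $\Delta$ has no zeros, (D2) is Majda's uniform condition. Otherwise it describes the generic class of weakly stable problems, called WR in \cite{BRSZ}, to which the D'yakov--Kontorovich shocks belong.

Near a zero as in (D2), the decaying modes, and with them the Evans function, continue analytically in polar coordinates to $\re\lambda<0$. By \cite{ZS,Z1}, the Evans function then has a branch of zeros $(\lambda_*(\rho),\rho\xi)$ with
\begin{equation}\label{branch}
\lambda_*(\rho)=i\tau_*\rho-\beta\rho^2+O(\rho^3),\qquad \rho\downarrow0.
\end{equation}
The strict \emph{refined stability condition} is:

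\medskip
(D3) $\re\beta>0$ at every zero of $\Delta$.

\subsection{Main results}

With $\D$ denoting spatial derivatives, set
\[
\|v\|_s^2=\sum_{|\alpha|\le s}\|(\e\D)^\alpha v\|_{L^2}^2,\qquad
\|v\|_{2,\infty}=\sum_{|\alpha|\le2}\|(\e\D)^\alpha v\|_{L^\infty}.
\]
Fix a smooth $\kappa(z)$ equal to $0$ for $z\le-1$ and to $1$ for $z\ge1$. Functions given on $\pm x\ge0$ are extended smoothly across $x=0$.

\begin{proposition}\label{p:app}
Assume (H0)--(H3) and (D2). For every $M\ge1$ there are
\begin{equation}\label{ua}
\psi^\e=\sum_{k=0}^M\e^k\psi^k(q),\qquad
u_a=\sum_{k=0}^M\e^k\Big(\kappa U^k_+(q,x)+(1-\kappa)U^k_-(q,x)+V^k(q,z)\Big)\Big|_{z=x/\e},
\end{equation}
with smooth terms, such that $\cR=\cN_\e(u_a,\nabla\psi^\e)$ is $O(\e^M)$ on $[0,T]$, in $L^2\cap L^\infty$, together with all $(\e\D)^\alpha\cR$. The $V^k$ decay exponentially in $z$, the $U^k_\pm$ with $k\ge1$ vanish for large $|x|$, and $\kappa U^0_+(q,0)+(1-\kappa)U_-^0(q,0)+V^0=\bar u$.
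\end{proposition}

From now on $x=x_d-\psi^\e(q)$, and $s>d/2+3$ is a fixed integer in the two theorems below.

\begin{theorem}\label{t:stab}
Assume (H0)--(H3) and (D1)--(D3). There is $K>0$ such that the following holds for all $M\ge N\ge2K$ and all sufficiently small $\e$. If $\|u_0-u_a(0)\|_s\le\e^N$, then the solution $u^\e$ of \eqref{sys} with data $u_0$ exists on $[0,T]$, and
\[
\sup_{0\le t\le T}\|u^\e(t)-u_a(t)\|_s\le\e^{N-K}.
\]
In particular, uniformly on $\pm x>0$,
\[
u^\e=U^0_\pm(q,x)+\bar u(q,x/\e)-U^0_\pm(q,0)+O(\e).
\]
In the original variables, $u^\e-U^0=O(\e^{1/p})$ in $L^\infty(0,T;L^p)$ for $2\le p<\infty$.
\end{theorem}

\begin{theorem}\label{t:inst}
Assume (H0)--(H3) and (D2). Suppose that at some point of the initial front there is an eigenvalue with $\re\lambda>0$; by \eqref{branch}, this is so if $\re\beta<0$ there. Then there is $c>0$ such that, for all $M\ge N\ge1$ and all sufficiently small $\e$, some solution of \eqref{sys} satisfies
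\[
\|u^\e(0)-u_a(0)\|_s\le\e^N,\qquad
\|u^\e(t_\e)-u_a(t_\e)\|_{L^\infty}\ge c,\qquad t_\e=O(\e|\log\e|).
\]
\end{theorem}

The growing perturbation has the form of an eigenmode $e^{(\lambda t+i\xi\cdot y)/\e}\Omega(x/\e)$. If the profiles are stable in one dimension, then $\xi\ne0$, and the layer develops cells of width $O(\e)$.

The following example shows that (D1)--(D3) are compatible with the presence of zeros of $\Delta$.

\begin{example}\label{ex}
Let $d=2$, $u=(v,w)\in\R\times\R^2$, $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sigma_3=\diag(1,-1)$. Consider the symmetric system
\begin{align*}
v_t+(v^2/2)_x+\big(6v-2v^3+\tfrac12w\cdot\sigma_1w\big)_y&=\e(v_{xx}+v_{yy}),\\
w_t+2\sigma_3w_x+\big((2+v)\sigma_1w\big)_y&=\e(w_{xx}+w_{yy}),
\end{align*}
with profile $\bar u=(-\tanh(z/2),0)$. It is strictly hyperbolic at the endstates, the linearized equations decouple, and (H0)--(H3) hold. Put $a_+=1$, $a_-=3$ and $\omega_\pm=(\lambda^2+a_\pm^2\xi^2)^{1/2}$, with $\re\omega_\pm\ge0$. Up to a nonzero factor,
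\[
\Delta=(\lambda+4i\xi)\big((\lambda+\omega_+)(\lambda+\omega_-)+a_+a_-\xi^2\big).
\]
We have $\re(\lambda+\omega_\pm)\ge0$ and $|\lambda+\omega_\pm|\ge a_\pm|\xi|$. So the second factor could vanish only if $|\lambda|=a_+|\xi|=a_-|\xi|$, which is impossible. The zero $\lambda=-4i\xi$ satisfies (D2), because $4>a_\pm$.

The $L^2$ energy identity excludes eigenvalues of the $w$-equation. For a decaying mode of the $v$-equation, Kato's inequality gives $(\re\lambda+\xi^2)\int|v|\le0$, and for $\xi=0$ the eigenvalues are real by Sturm--Liouville theory. Hence (D1) holds and $\re\beta\ge\xi^2$.

The hypotheses are open (see the end of Section \ref{s:low}). They therefore hold for every curved shock whose states and slopes at the front are near these, including those with $w\ne0$, for which the equations are coupled.
\end{example}

\subsection{Discussion and open problems}

The closest earlier results are \cite{GMWZ1,GMWZ2}, which treat curved shocks under the uniform Evans condition and extend the one-dimensional theorem of Goodman and Xin \cite{GX}. The refined condition has been used for the long-time stability of planar shocks \cite{Z1,Z2}, where the Fourier transform is available. The recent inviscid limits \cite{CCVW,W} also concern planar shocks. On the inviscid side, Coulombel \cite{C1,C2} proved estimates with loss of a derivative for weakly stable problems, and Coulombel and Secchi \cite{CS} constructed weakly stable shocks in isentropic gas dynamics.

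The difficulty is that the frozen estimate loses a factor $1/m$, where
\[
m=\gamma/|\zeta|+\e|\zeta|,
\]
$\zeta$ is the space-time frequency and $\gamma$ the Laplace weight. An estimate with this loss cannot absorb the zero-order terms produced by variable coefficients. We show that the loss affects only the front and the outgoing waves. The incoming waves at weak frequencies satisfy a separate estimate without loss, whose error terms have exactly the size $m$.

Following bicharacteristics and decoupling the modes is Coulombel's idea. The new points are that the \emph{inviscid} bicharacteristics suffice for the viscous problem, and that (D3) supplies the weight $m$ in the boundary equation. The passage through the layer, with the front as an additional unknown, follows \cite{MZ1,GW,GMWZ1}. The damping estimate is of the type in \cite{Ka,Z2}, and the instability argument is of the type in \cite{Gr}.

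Several things are not proved here. As in \cite{GMWZ2}, the inviscid shock is given and the spectral conditions are hypotheses. We do not verify (D1) and (D3) for a particular gas; numerical methods for this are described in \cite{BSZ,HLZ}. The case $\re\beta=0$ is excluded, as is a zero of $\Delta$ at a glancing frequency, which marks the boundary between uniform and weak stability. Finally, Theorem \ref{t:inst} concerns the layer. Whether the resulting cellular solutions still converge to $U^0$ in $L^p$ is open.

\section{Estimates at weakly stable frequencies}\label{s:abs}

\subsection{Symbols and symmetrizers}

In this section $q\in\R^d$ and $x\ge0$. Let $\zeta=(\gamma,\eta)$, with $\eta=(\tau,\xi)$ dual to $q$, $\gamma\ge1$ and $\lambda=\gamma+i\tau$. The point $\hat\zeta=\zeta/|\zeta|$ lies in the closed hemisphere $\mathbb S=\{\hat\gamma\ge0\}$. Given a small $\rho_0>0$, let $\varrho$ be smooth and nondecreasing, with $\varrho(a)=a$ for $a\le\rho_0$, and constant and at most $2\rho_0$ for $a\ge2\rho_0$. For $0\le\e\le1$ put
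\[
\rho=\varrho(\e|\zeta|),\qquad m=\hat\gamma+\rho .
\]
Then
\begin{equation}\label{m}
|\zeta|^{-1}\le m/\gamma,\qquad m\le2,\qquad
\e^{1/2}\lesssim\gamma^{-1/2}m\quad\text{if }\e\gamma\le1 .
\end{equation}

For a weight $\mu$ that is a product of powers of $m$ and $|\zeta|$, let $\bS(\mu)$ be the class of symbols with $|\D_{q,x}^\alpha\D_\eta^{\alpha'} a|\lesssim\mu|\zeta|^{-|\alpha'|}$, uniformly in $\gamma$ and $\e$. Put $\bS^k=\bS(|\zeta|^k)$. We quantize in $q$ only, and identify a function of $\zeta$ with its Fourier multiplier. We use composition, $L^2$ boundedness, and the sharp G\aa rding inequality for systems \cite[Ch.~18]{Ho}. The last says that $\re\Op(a)\ge-C$ if $a\in\bS^1$ and $\re a\ge0$. The $L^2$ norms in $(q,x)$ and in $q$ are written $\|\cdot\|$ and $|\cdot|$.

We need one result on frozen coefficients. At a constant state, the linearized equations form a first-order system in $x$. For small $\e|\zeta|$ this system has a slow $n\times n$ block $|\zeta|\hat H(p,\hat\zeta,\e|\zeta|)$, with $\hat H(p,\hat\zeta,0)=\mathcal H(\hat\zeta)$; see Section \ref{s:low}. Here $p$ is a parameter on which the state and the slope depend smoothly.

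\begin{lemma}[\cite{MZ1,MZ2,GMWZ3}]\label{l:MZ}
Assume (H0) and (H1), with $A_d$ and $A_d^{11}$ invertible. The stable subspace of $\pm\hat H$, defined for $\hat\gamma+\rho>0$, extends continuously to $\hat\gamma=\rho=0$. At each point $(p_0,\hat\zeta,0)$ there is a projection $\Pi$ onto it with the following property. For every $k$ there is a smooth Hermitian $\Sigma$ near that point with
\[
\re\Sigma(\pm\hat H)\ge c(\hat\gamma+\rho)\ \text{ nearby},\qquad
\Sigma\ge k(I-\Pi)^*(I-\Pi)-\Pi^*\Pi\ \text{ at the point}.
\]
For $\rho=0$ this holds for every noncharacteristic symmetrizable hyperbolic system of constant multiplicity \cite{Kr,M,Me}.
\end{lemma}

\subsection{The basic estimate}

Consider
\begin{equation}\label{abs}
\D_xY=\Op(H+E)Y+f\quad(x>0),\qquad
\Op(\Gamma+\Gamma_{-1})X=g,\qquad X=(Y(0),\Phi),
\end{equation}
where $\Phi(q)\in\C^k$ is an additional boundary unknown. We take $E\in\bS^0$, $\Gamma_{-1}\in\bS^{-1}$, and
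\[
H=|\zeta|\hat H(p(q,x),\hat\zeta,\rho),\qquad\Gamma=\hat\Gamma(p(q,0),\hat\zeta,\rho),
\]
with $\hat H,\hat\Gamma$ smooth near $\{p_0\}\times\mathbb S\times\{0\}$. Both $H$ and $E$ are block diagonal with respect to a splitting of $Y$ into two \emph{sides}. We assume the following.

\medskip
(K1) The stable subspace $\EE(\hat\zeta)$ of $\hat H(p_0,\hat\zeta,0)$ extends continuously to $\mathbb S$. For each $\hat\zeta$ and each subspace $\mathbb K$ with $\mathbb K\cap\EE(\hat\zeta)=0$, there is a smooth Hermitian $\Sigma$ near $(p_0,\hat\zeta,0)$, positive definite on $\mathbb K$, with $\re\Sigma\hat H\ge c(\hat\gamma+\rho)$.

\medskip
(K2) $\hat\Gamma$ has $\dim\EE+k$ rows. Call $\hat\zeta$ \emph{weak} if $\hat\Gamma(p_0,\hat\zeta,0)$ is not invertible on $\EE\times\C^k$. Weak points lie in $\hat\gamma=0$. Near each of them, $\hat H$ has a smooth block diagonalization with blocks
\[
\hat H_j=i\nu_j(p,\hat\eta)I+O(\hat\gamma+\rho).
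\]
The $\nu_j$ are real, homogeneous of degree one, and distinct on each side. Each block is either stable or unstable for $\hat\gamma>0=\rho$. Let $\cM$ be the restriction of $\hat\Gamma$ to the product of the stable blocks with $\C^k$, in smooth bases. There is a smooth $e\ne0$ with
\begin{equation}\label{K2}
\re(e\det\cM)\ge c(\hat\gamma+\rho).
\end{equation}

Inequality \eqref{K2} is needed only for $p$ in a fixed set containing the values $p(q,0)$. If $\e=0$, both hypotheses are needed only for $\rho=0$. Lemma \ref{l:MZ}, applied on each side with $k$ large, gives (K1).

\begin{proposition}\label{p:abs}
Assume (K1) and (K2), and let $\rho_0$ and $\delta_0$ be sufficiently small. Let $p$ have bounded derivatives, be constant for $x\ge1$, and satisfy
\[
|p-p_0|\le\delta_0,\qquad\int_0^\infty\sup_q|\D_qp|\,dx\le\delta_0 .
\]
For $E$ and $\Gamma_{-1}$ in bounded sets, there are $C$ and $\gamma_0$ such that solutions $Y\in H^1$, $\Phi\in L^2$ of \eqref{abs} satisfy
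\begin{equation}\label{main}
\gamma^{1/2}\|mY\|+|mX|\le C\big(\gamma^{-1/2}\|f\|+|g|\big),\qquad\gamma\ge\gamma_0,\quad0\le\e\le1.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{m}, operators of order $-1$ applied to $X$ are $O(\gamma^{-1}|mX|)$, and can be absorbed. In particular we may take $\Gamma_{-1}=0$.

\emph{Step 1: the weighted estimate.} At a point that is not weak, choose $\Sigma$ by (K1) to be positive on the $Y$-projection of $\ker\hat\Gamma$. Then $\diag(\Sigma,0)+C\hat\Gamma^*\hat\Gamma>0$ nearby, for large $C$. At a weak point choose any $\Sigma$ from (K1). Patch these with a finite partition $\sum\chi_i(\hat\zeta)^2=1$. The resulting $\Sigma\in\bS^0$ satisfies
\[
\re\Sigma H\ge c\gamma,\qquad
\diag(\Sigma,0)+C\Big(\Gamma^*\Gamma+\sum_{i\ \rm weak}\chi_i^2\Big)\ge c .
\]
Conjugation by $m$ changes $H$ by $\bS^0$ and $\Gamma$ by $\bS^{-1}$. Integrate $\D_x\re(\Op(\Sigma)mY,mY)$ over $x>0$ and apply G\aa rding's inequality in the interior and on the boundary. For large $\gamma$ this gives
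\begin{equation}\label{s1}
\gamma^{1/2}\|mY\|+|mX|\lesssim\gamma^{-1/2}\|f\|+|g|+\sum_{i\ \rm weak}|m\chi_iX| .
\end{equation}

\emph{Step 2: incoming waves.} Fix a weak $\chi=\chi_i$, of small support. Near it write the spectral projections as $\Pi_j=R_jL_j$, with $L_jR_j=I$, $L_jH=H_jL_j$ and $HR_j=R_jH_j$. Then $H_j=i\nu_j(p,\eta)+\bS(m|\zeta|)$. Let $\Pi_u$ be the sum of the unstable $\Pi_j$. We claim the \emph{unweighted} bound
\begin{equation}\label{s2}
|\Op(\chi\Pi_u)Y(0)|\lesssim\gamma^{-1/2}\big(\|f\|+\|mY\|\big)+\gamma^{-1}|mX| .
\end{equation}

Fix an unstable $j$. Solve
\begin{equation}\label{transport}
\D_x\chi_j+\D_q\nu_j\cdot\D_\eta\chi_j-\D_\eta\nu_j\cdot\D_q\chi_j=0
\end{equation}
backward in $x$, with $\chi_j$ equal for $x\ge1$ to a fixed conic cutoff in $\eta$ that is one near $\operatorname{supp}\chi$. Along characteristics the direction of $\eta$ changes by $O(\delta_0)$. So $\chi_j$ remains supported where (K2) holds, and equals one near $\operatorname{supp}\chi$ at $x=0$. Multiply it by a cutoff in $\hat\gamma$ equal to one on $\operatorname{supp}\chi$ and near $\hat\gamma=0$. Then $\chi_j\in\bS^0$, and \eqref{transport} holds modulo $\bS(m)$.

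Put $Q=\chi_jL_j$. Modulo $\bS^{-1}\subset\bS(m)$, the operator $\Op(\D_xQ)+\Op(Q)\Op(H+E)-\Op(H_j)\Op(Q)$ has symbol
\[
\Theta=\D_xQ+QE-i\big(\D_\eta Q\cdot\D_qH-\D_\eta H_j\cdot\D_qQ\big)\in\bS^0 .
\]
Differentiating $L_jH=H_jL_j$ gives
\[
L_j(\D_qH)R_j=\D_qH_j+[H_j,(\D_qL_j)R_j]=i\D_q\nu_j+\bS(m|\zeta|).
\]
Hence the terms of $\Theta R_j$ in which a derivative falls on $\chi_j$ add up to the left side of \eqref{transport}, modulo $\bS(m)$. The other terms contain the factor $\chi_j$. Thus $\Theta\Pi_j=E_jQ+\bS(m)$ for some $E_j\in\bS^0$.

The remaining components of $\Theta$ belong to the same side as $j$. Summing over that side, put
\[
Q'=\sum_{l\ne j}\frac{i\,\Theta\Pi_l}{\nu_l-\nu_j}\in\bS^{-1},
\qquad\text{so that}\qquad
Q'H-H_jQ'=-\sum_{l\ne j}\Theta\Pi_l+\bS(m).
\]
Then $Z=\Op(Q+Q')Y$ satisfies
\begin{equation}\label{Z}
\D_xZ=\Op(H_j+E_j)Z+f_Z,\qquad\|f_Z\|\lesssim\|f\|+\|mY\| .
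\end{equation}

Take a local $\Sigma$ from (K1) and let $\Sigma_j=R_j^*\Sigma R_j$. Then $\re\Sigma_j(H_j-i\nu_j)\ge cm|\zeta|$, while $H_j-i\nu_j=O(m|\zeta|)$. So $\Sigma_j$ is uniformly invertible, and it is positive by Lyapunov's theorem, the block being unstable. Away from the support of $\chi_j$, extend $\Sigma_j$ and $\Sigma_jH_j$ by convex interpolation with $I$ and $|\zeta|I$. This does not affect \eqref{Z}. The energy argument of Step 1, now with a positive symmetrizer, gives $|Z(0)|\lesssim\gamma^{-1/2}\|f_Z\|$. Finally, $\Op(\chi\Pi_j)Y(0)=\Op(\chi R_j)Z(0)$ up to an operator of order $-1$ applied to $Y(0)$. This proves \eqref{s2}.

\emph{Step 3: the boundary equation.} Let $L_s$ collect the stable $L_j$, and put $X'=\Op(\chi\diag(L_s,I))X$. With $\Gamma_Y$ the part of $\Gamma$ acting on $Y(0)$, we have
\[
\chi\Gamma=\cM\,\chi\diag(L_s,I)+(\Gamma_Y\chi\Pi_u,\,0).
\]
Multiply by $e$ times the adjugate of $\cM$. Let $\Lambda\in\bS^1$ be the scalar symbol $|\zeta|e\det\cM$, extended away from $\operatorname{supp}\chi$ by interpolation with $|\zeta|$. Then $\re\Lambda\ge cm|\zeta|$, and
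\[
\Op(\Lambda)X'=|\zeta|G,\qquad|G|\lesssim|g|+|\Op(\chi\Pi_u)Y(0)|+\gamma^{-1}|mX| .
\]
Pair this with $\mu^2X'$, where $\mu=(m/|\zeta|)^{1/2}$. The sharp G\aa rding inequality, applied to $\Lambda-cm|\zeta|$ and $\mu X'$, gives
\[
c|mX'|^2-C|\mu X'|^2\le|G|\,|mX'| .
\]
Since $\mu^2\le m^2/\gamma$, we obtain $|mX'|\lesssim|G|$. Moreover
\[
|m\chi X|\lesssim|mX'|+|\Op(\chi\Pi_u)Y(0)|+\gamma^{-1}|mX| .
\]
Insert this and \eqref{s2} into \eqref{s1}. The terms $\gamma^{-1/2}\|mY\|$ and $\gamma^{-1}|mX|$ are absorbed for large $\gamma$, and \eqref{main} follows.
\end{proof}

\section{Approximate solutions}\label{s:app}

\subsection{Model problems}

Let $P_0=(q_0,0)$ be a point of the front, and let $\vartheta$ be smooth, equal to one on $[0,1]$ and to zero on $[2,\infty)$. For $P=(q,x)\in\R^{d+1}$ put
\[
\pi(P)=P_0+(P-P_0)\,\vartheta(|P-P_0|/\delta).
\]
A \emph{model problem} is obtained by composing with $\pi$ the slow arguments $(q,x)$ of the states and slopes. In layer terms and boundary terms we use $\pi(q,0)$. The model agrees with the true problem for $|P-P_0|\le\delta$. Since $|\nabla\pi|\le C$ uniformly in $\delta$, the map $p=\pi$ satisfies the conditions of Proposition \ref{p:abs} when $\delta$ is small. We always reflect $x<0$ onto $x>0$; this gives the two sides in \eqref{abs}.

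\subsection{The linearized inviscid problem}

Let $\mathcal LU=\D_t(A_0U)+\sum\D_j(A_jU)$, with coefficients evaluated at $U^0$. The next lemma is in the spirit of \cite{C1,C2}. We prove it because we need it for general systems and large curved fronts.

\begin{lemma}\label{l:inv}
Assume (H0)--(H2) and (D2). Let $f_\pm$ and $g$ be smooth, and vanish for $t\le t_0$ and for large $|x|$. Then
\begin{equation}\label{inv}
\mathcal LU_\pm=f_\pm\quad(\pm x>0),\qquad
[A_dU]-b(\D_q)\varphi+\varphi[A_d\D_xU^0]=g\quad(x=0),
\end{equation}
where $b(\D_q)\varphi=\varphi_t[f_0]+\sum_{j<d}\varphi_{y_j}[f_j]$, has a smooth solution with the same vanishing properties, on any compact subinterval of the lifespan of $U^0$.
\end{lemma}

\begin{proof}
Consider first a model problem, with compactly supported data. After conjugation by $e^{-\gamma t}$ it has the form \eqref{abs}, with $\e=0$, $Y=A_dU$ and $\Phi=|\zeta|\varphi$. The weak points are the zeros of $\Delta$.

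Near a zero, the eigenvalues of $\mathcal H_\pm$ are semisimple, hence nonglancing. By (H1) they are smooth, and they give the blocks in (K2). For imaginary $\lambda$ these blocks have real bases and $b$ is imaginary, so $i\Delta$ is real. Its simple zero therefore persists as an imaginary zero $i\tau_*(p,\xi)$ for all nearby parameters. By holomorphy in $\lambda$,
\begin{equation}\label{factor}
e\Delta=\hat\lambda-i\tau_*(p,\hat\xi)\quad\text{on }\mathbb S\text{ near the zero},
\end{equation}
with $e$ smooth and nonzero. Thus (K2) holds. Conjugating by $|\zeta|^l$ only changes $E$ and $\Gamma_{-1}$. So for each real $l$ and large $\gamma$, \eqref{main} bounds $(Y,X)$ in tangential $H^{l-1}$ by $(f,g)$ in tangential $H^l$.

The adjoint problem has interior symbol $-H^*$, a boundary unknown $h$, and principal boundary operator
\[
(Z(0),h)\mapsto\big(\Gamma_Y^*h-Z(0),\ \Gamma_\Phi^*h\big).
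\]
It satisfies (K1), by Lemma \ref{l:MZ} for the transposed system. Its stable subspace is $\EE^\perp$. Eliminating $Z(0)$ shows that its determinant is $\overline{\det\cM}$ times a smooth nonzero factor, so it satisfies (K2). The adjoint estimate and the Hahn--Banach theorem now give a solution in $H^{l-1}$. For large $l$ it is unique, and normal derivatives are obtained from the equation.

All this remains true with $t$ replaced by $t-a\cdot y$, for $|a|\le a_0$ small. Indeed, symmetric hyperbolicity, constant multiplicity and \eqref{factor} persist, and $a$ may be included in $p$. The solution does not depend on the weight $e^{-\gamma(t-a\cdot y)}$. To see this, take two weights whose exponents have gradients within distance one. Both solutions lie in the space defined by a smoothed minimum of the weights. Conjugation by that minimum changes only $E$ and $\Gamma_{-1}$, by bounded amounts, so uniqueness applies.

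Letting $\gamma\to\infty$, we find that the solution is supported in every half-space $\{t-a\cdot y\ge c\}$ containing the support of the data. Together with the usual energy estimate away from $x=0$, this gives finite speed of propagation. The solution is also independent of $l$, hence smooth.

Finally, cover the relevant compact part of the front by finitely many model problems. Away from the front use the symmetric hyperbolic Cauchy problem. By finite speed and a partition of the data, there is $h_0>0$ such that data vanishing for $t\le t_1$ admit a solution of \eqref{inv} for $t\le t_1+2h_0$, which also vanishes for $t\le t_1$. Cut it off between $t_1+h_0$ and $t_1+2h_0$. The remaining data are smooth and vanish for $t\le t_1+h_0$. Finitely many repetitions finish the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:app}}

We follow the scheme of \cite{GW,GMWZ1,GMWZ2}. Expansions of the form \eqref{ua} are preserved by smooth nonlinear operations, since $x^lV(q,x/\e)=\e^l(z^lV)|_{z=x/\e}$. Suppose that the terms of order less than $k$ have been chosen so that the residual is
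\[
\e^k\big(\kappa\cR_++(1-\kappa)\cR_-\big)+\e^{k-1}\cR_0(q,z)+\dots,
\]
with $\cR_0$ exponentially decaying, and with outer and layer terms of higher order omitted. For $k=1$ this follows from the inviscid equation and the profile equation.

Add the terms of order $k$, and put $U=U^k-\psi^k\D_xU^0$. Differentiating the inviscid equation in $x$ shows that the leading outer residual becomes $\cR_\pm+\mathcal LU_\pm$. The leading layer residual becomes $\cR_0+\D_zJ$, where
\[
J=\fL\big(\kappa U_+^k(q,0)+(1-\kappa)U^k_-(q,0)+V^k\big)
+\D_{\nabla\psi}\big(f_d(\bar u)-B_{dd}(\bar u)\bar u'\big)\nabla\psi^k .
\]
The jump $J(+\infty)-J(-\infty)$ is the boundary expression in \eqref{inv}, with $\varphi=\psi^k$.

Solve \eqref{inv} with $f_\pm=-\cR_\pm$ and $g=-\int\cR_0\,dz$. Here $\cR_\pm$ and $\cR_0$ are first cut off at negative times, which does not affect $[0,T]$. The equation $J(z)=J(-\infty)-\int_{-\infty}^z\cR_0$ then prescribes $\fL V^k$ as an exponentially decaying function. By (H3) it has a unique decaying solution orthogonal to $\bar u'$, which is smooth in $q$. This completes the induction. \qed

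\section{Linear estimates}

Let $L$ be the linearization of $\cN_\e(\cdot,\nabla\psi^\e)$ about $u_a$, or one of its models. It has the form
\begin{equation}\label{L}
Lv=\D_t(A_0v)+\sum_{j=1}^d\D_jF_j(v),\qquad
F_j(v)=A_jv-\e\sum_k\big(B_{jk}\D_kv+(dB_{jk}v)\D_ku_a\big).
\end{equation}
Throughout, $\e$ is small depending on $M$ and $\delta$. The letter $\theta$ denotes a positive decay rate, which may be reduced finitely many times.

\subsection{Damping estimate}

\begin{lemma}\label{l:damp}
Let $l\ge1$. There is a quadratic functional $\cE\approx\|v\|_l^2$ such that solutions of $Lv=f$ satisfy
\begin{equation}\label{damp}
\e\cE'+c\big(\cE+\|v^{II}\|_{l+1}^2\big)\le C\big(\|v\|_0^2+\|\e f\|_l^2\big),
\end{equation}
with $c$ and $C$ independent of $M$ and $\delta$. The same inequality holds with $v=u-u_a$ and $f=\cR$, for $u$ a solution of \eqref{sys}, as long as $\|v\|_{2,\infty}$ is small. Both statements persist with a spatial weight $e^\phi$, if the derivatives $(\e\D)^\alpha\phi$, $1\le|\alpha|\le l+2$, are small.
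\end{lemma}

\begin{proof}
Rescale all variables by $\e$ and multiply by $S$. The equation becomes
\[
a_0v_t+\sum a_j\D_jv-\sum\D_j(\tilde b_{jk}\D_kv)=\sum c_j\D_jv+c_0v+Sf,
\]
where $a_j=SA_j$, $\tilde b_{jk}=SB_{jk}$, and the first row of each $c_j$, $j\ge1$, is zero. The $c_j$ and the derivatives of the coefficients are $O(\iota)$, where $\iota=e^{-\theta\langle z\rangle}+o(1)$.

Define a bounded positive weight by $\omega'=-C_*\operatorname{sgn}(a_d^{11})e^{-\theta\langle z\rangle}\omega$, the sign being that along the profiles. Put
\[
\cE_l=\sum_{|\alpha|=l}\int\omega\,\D^\alpha v\cdot a_0\D^\alpha v,\qquad
\cE_\times=\sum_{|\alpha|=l-1}\int\omega\,a_0^{22}\D^\alpha v^{II}\cdot\sum_ja_j^{21}\D_j\D^\alpha v^I .
\]
For $\cE_l$, apply $a_0\D^\alpha a_0^{-1}$ to the equation. Use symmetry and G\aa rding's inequality, and integrate the terms $c_j\D_j\D^\alpha v^I$ by parts. For $\cE_\times$, use the second row of the equation and $|\sum\xi_ja_j^{21}|\ge c|\xi|$, and integrate the term containing $\D_t\D_j\D^\alpha v^I$ by parts in $x_j$. This gives
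\begin{align*}
\cE_l'&\le-c\int\omega|\nabla^{l+1}v^{II}|^2
+\int\omega\big(C\iota-cC_*e^{-\theta\langle z\rangle}\big)|\nabla^lv^I|^2+\text{l.o.t.},\\
\cE_\times'&\le-c\int\omega|\nabla^lv^I|^2
+C\int\omega\big(|\nabla^{l+1}v^{II}|^2+\iota|\nabla^lv^I|^2\big)+\text{l.o.t.}
\end{align*}
The displayed constants $c$ and $C$ do not depend on $C_*$. By interpolation, the lower-order terms are bounded by an arbitrarily small multiple of $\|v^I\|_l^2+\|v^{II}\|_{l+1}^2$ plus a multiple of $\|v\|_0^2+\|f\|_l^2$.

Take $C_*$ large. Let $\cE$ be $\cE_l$ plus a small multiple of $\cE_\times$ plus a large multiple of $\int v\cdot a_0v$. The derivative of the last term is at most $C(\|v\|_0^2+\|f\|_0^2)$, and \eqref{damp} follows. If $r=n$, omit $\omega$ and $\cE_\times$.

A difference of solutions satisfies an equation of the same form, with principal coefficients evaluated at $u$. By Moser's inequalities, the additional terms are bounded by $C\|v\|_{2,\infty}(\|v\|_l^2+\|v^{II}\|_{l+1}^2+\|f\|_l^2)$, and are absorbed. A weight $e^\phi$ contributes only to the $o(1)$ in $\iota$; in that case Moser's inequalities are applied on unit balls and summed.
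\end{proof}

If the derivatives $(\e\D)^\alpha\phi$ are merely bounded, the same computation without $\omega$ and $\cE_\times$ gives the \emph{rough estimate}: $e^\phi v$ grows in $\|\cdot\|_1$ at most like $e^{C_1t/\e}$, with the corresponding time-integrated bound on $\|e^\phi v^{II}\|_2$.

\subsection{Reduction to low frequencies}

In this subsection and the next, $L$ is a model operator, and all norms include integration over $t\in\R$ with weight $e^{-\gamma t}$. Fourier multipliers act on $e^{-\gamma t}v$. We write $\|v\|=\|v\|_0$ and
\[
\|v\|_*=\|v\|_1+\|v^{II}\|_2+\|\e\D_tv\| .
\]
Enlarge $C_1$ so that causal solutions have finite norm for $\gamma=C_1/\e$.

\begin{proposition}\label{p:loc}
Assume (H0)--(H3) and (D1)--(D3). For each $q_0$, and $\delta$ small, there is $\gamma_0$ such that
\begin{equation}\label{loc}
\|v\|_*\le C\e^{-1/2}\|Lv\|_1,\qquad\gamma_0\le\gamma\le C_1/\e,
\end{equation}
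whenever both sides are finite.
\end{proposition}

The main step is the following lemma, proved in Section \ref{s:low}.

\begin{lemma}\label{l:low}
Let $\rho_0$ and $\delta$ be small and $\gamma\ge\gamma_0$. If $v$ has spectrum in $\e|\zeta|\le\rho_0/2$, then
$\|v\|\lesssim\e^{-1/2}\|Lv\|+\e\|v\|_*$.
\end{lemma}

We first write $Lv=f$ as a first-order system in $x$. Let $V=(F_d(v),v^{II})$. Since $A_d^{11}\ne0$, the first component of $F_d(v)$ determines $v^I$. Its second component determines $\e\D_xv^{II}$, and \eqref{L} determines $\D_xF_d(v)$. Hence
\begin{equation}\label{first}
\e\D_xV=\Op(\cG)V+\e(f,0),
\end{equation}
where $\cG$ is a polynomial in $\e\zeta$. Let $\cG_\pm$ be its frozen values at the outer states. At $\e\zeta=0$ they have the form $\left(\begin{smallmatrix}0&0\\ *&P_\pm\end{smallmatrix}\right)$, with $P_\pm$ the hyperbolic matrices in (H3).

\begin{proof}[Proof of Proposition \ref{p:loc}]
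Let $f=Lv$. Lemma \ref{l:damp} and the equation give
\begin{equation}\label{hi}
\|v\|_*\lesssim\|v\|+\|\e f\|_1 .
\end{equation}
The part of $v$ with $\e|\zeta|\ge\rho_1$ has $L^2$ norm $O(\rho_1^{-1})\|v\|_*$. Fix $\rho_1$, independently of $\delta$, so large that this is absorbed in \eqref{hi}.

By (H0), the matrices $\cG_\pm$ have no imaginary eigenvalue when $\re\lambda\ge0$, $\zeta\ne0$. Indeed, for a Fourier mode with nonzero spatial frequency, the energy identity gives $v^{II}=0$, and the coupling condition then gives $v^I=0$. By continuity from small $\zeta$, the decaying dimensions add up to $(n-1)+(r+1)=n+r$. So $L_{q_0}(\lambda,\xi):H^1\times H^2\to L^2$ is Fredholm of index zero. By (D1) it is invertible, uniformly on compact sets of such frequencies.

Let $\chi_1(\e\zeta)$ be one for $\rho_0/5\le\e|\zeta|\le\rho_1$, and supported in $\rho_0/8\le\e|\zeta|\le2\rho_1$. The operator $\e L$ differs from its frozen version at $q_0$ by $O(\delta)$, as a map from $\|\cdot\|_*$ to $\|\cdot\|$. Its commutator with $\chi_1$ is $O(\e)$ in the same sense. For $\delta$ small we conclude that
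\begin{equation}\label{med}
\|\chi_1v\|_*\lesssim\|\e f\|+\e\|v\|_* .
\end{equation}

Let $\chi_0(\e\zeta)$ be one for $\e|\zeta|\le\rho_0/4$ and zero for $\e|\zeta|\ge\rho_0/2$. Since $\chi_1=1$ near $\operatorname{supp}\nabla\chi_0$,
\[
\|[L,\chi_0]v\|\lesssim\|\chi_1v\|_*+\e\|v\|_*\lesssim\|\e f\|+\e\|v\|_* .
\]
Lemma \ref{l:low} now gives $\|\chi_0v\|\lesssim\e^{-1/2}\|f\|+\e^{1/2}\|v\|_*$. With \eqref{hi} and \eqref{med}, this proves \eqref{loc}.
\end{proof}

\subsection{Low frequencies: proof of Lemma \ref{l:low}}\label{s:low}

We may assume $\e\gamma\le\rho_0/2$. Put $f=Lv$ and $z=x/\e$.

\emph{Step 1: extraction of the front.} Let $\bar u=\bar u(\pi(q,0),z)$ and $\ell=(\bar u^{II})'(q_0,0)$. Then $\ell\ne0$, since $\bar u^{II}$ is a nonconstant solution of an autonomous equation. Write
\[
v=w+\e^{-1}\varphi(q)\bar u',\qquad\ell\cdot w^{II}|_{x=0}=0,\qquad\Phi=|\zeta|\varphi .
\]
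Because $\fL\bar u'=0$, the term of order $\e^{-1}$ cancels in $F_d(\e^{-1}\varphi\bar u')$. Therefore $W=(F_d(w),w^{II})$ satisfies
\begin{equation}\label{W}
\e\D_xW=\Op(\cG)W-\sum_{|\alpha|\le1}\Op(\mathcal B_\alpha)\zeta^\alpha\varphi+\e(f,0)+O(\e e^{-\theta|z|})\Phi .
\end{equation}
Here $O(\cdot)$ denotes an operator on $L^2_q$ of the indicated norm. The symbols $\mathcal B_\alpha(q,z,\e\zeta)$ decay exponentially in $z$ and have only an $F_d$-component. At $\e\zeta=0$, \eqref{L} shows that $\sum_{|\alpha|=1}\mathcal B_\alpha\zeta^\alpha$ is the $z$-derivative of $\lambda f_0(\bar u)+i\sum\xi_jf_j(\bar u)$ plus the $z$-derivative of a decaying function. Thus
\begin{equation}\label{intB}
\int_\R\sum_{|\alpha|=1}\mathcal B_\alpha(q,z,0)\zeta^\alpha\,dz=(b(\lambda,\xi),0).
\end{equation}

Multiplication by functions smooth in $q$ preserves the spectral localization of $v$ up to $O(\e^\infty)$. We may therefore cut off $W$ and $\varphi$ to $\e|\zeta|\le3\rho_0/4$, and alter all symbols freely for $\e|\zeta|\ge\rho_0$. The errors are $O(\e^\infty)\|v\|_*$; we omit them, as they are covered by the last term in the lemma. We use below that composition of symbols smooth in $(q,\e\zeta)$ has an expansion in powers of $\e$.

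\emph{Step 2: conjugation.} On each side,
\[
\cG=\cG_\pm(\pi(q,x),\e\zeta)+\cG_\pm^{\rm lay}(\pi(q,0),z,\e\zeta)+\e\cG_1(q,x,\e\zeta)+O(\e e^{-\theta|z|}),
\]
where $\cG^{\rm lay}_\pm$ decays exponentially and $\cG_1$ is uniformly smooth in $(q,x)$.

The conjugation lemma \cite{MZ1} states that a smooth family of linear ODEs whose coefficients converge exponentially is, locally in the parameters, smoothly conjugate to its limit. It gives a boundedly invertible $\mathcal W(q,z,\e\zeta)=I+O(e^{-\theta|z|})$ on each half-line, with
\[
\D_z\mathcal W=(\cG_\pm+\cG^{\rm lay}_\pm)\mathcal W-\mathcal W\cG_\pm,
\]
slow arguments being taken at $x=0$. Reflect the left side. For $\rho_0$ small there is also a smooth $\mathcal T(\pi(q,x),\e\zeta)$ that reduces the limiting matrix to
\[
\mathcal D=\diag(\e H,P^u,P^s),\qquad H=|\zeta|\hat H(\pi(q,x),\hat\zeta,\e|\zeta|).
\]
The blocks $P^u$ and $P^s$ are uniformly unstable and stable. We normalize $\mathcal T$ so that the first coordinate is $F_d$ at $\e\zeta=0$. Then $\hat H|_{\rho=0}=\diag(\mathcal H_+,-\mathcal H_-)$.

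Put $\mathcal S=\mathcal T^{-1}\mathcal W^{-1}$. With slow arguments at $x=0$, let $\Xi_\alpha$ be the exponentially decaying solution of $\D_z\Xi_\alpha=\mathcal D\Xi_\alpha-\mathcal S\mathcal B_\alpha$ obtained by integrating the $P^s$ component from $0$ and the others from infinity. This is possible since $|\e H|\lesssim\rho_0\ll\theta$. Define
\[
Y=(Y_H,Y_u,Y_s)=\Op(\mathcal S)W-\sum_\alpha\Op(\Xi_\alpha)\zeta^\alpha\varphi .
\]
The terms of order $\e^0$ in \eqref{W} are now block diagonal, and the source has been removed. Freezing $x$ at $0$ in a layer term costs $O(|x|e^{-\theta z})$, which is $O(\e e^{-\theta z})$ after reducing $\theta$. Each term of order $\e$ is the sum of an outer symbol, smooth in $(q,x)$, and an exponentially decaying one. Hence, with $E\in\bS^0$ not coupling the two sides,
\begin{equation}\label{Y}
\begin{gathered}
\D_xY=\Op\big(\diag(H,\e^{-1}P^u,\e^{-1}P^s)+E\big)Y+h,\\
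|h(x)|\lesssim|f(x)|+\e|Y(x)|+e^{-\theta x/\e}\big(|Y(x)|+|\Phi|\big).
\end{gathered}
\end{equation}

Put $X=(Y_H(0),Y_s(0),\Phi)$. The $n+r+1$ conditions $[W]=0$ and $\ell\cdot w^{II}(0)=0$ become
\begin{equation}\label{bc}
\Op(\Gamma)X=g,\qquad|g|\lesssim|Y_u(0)|+\e|X|+|\varphi| .
\end{equation}
The symbol $\Gamma$ is obtained by inserting $W=\mathcal S^{-1}(Y+\sum_{|\alpha|=1}\Xi_\alpha\zeta^\alpha\Phi/|\zeta|)$, with $Y_u=0$, in these conditions. We regard $(Y_s(0),\Phi)\in\C^{r+2}$ as the additional boundary unknown in \eqref{abs}. Since $\dim\EE=n-1$, the number of rows is as required in (K2).

\emph{Step 3: the determinant.} Lemma \ref{l:MZ} gives (K1). We verify (K2).

At $\rho=0$ the frozen equations are $\fL w=F_d$ and $\D_zF_d=-\sum_{|\alpha|=1}\mathcal B_\alpha\hat\zeta^\alpha\Phi$. By \eqref{intB}, the rows $[F_d]=0$ of $\Gamma$ do not involve $Y_s$, and are the inviscid conditions $[Y_H]+b(\hat\zeta)\Phi=0$. The remaining $r+1$ rows are invertible on $Y_s(0)$. Indeed, a null vector would give a decaying solution of $\fL w=0$ with $\ell\cdot w^{II}(0)=0$, and this is zero by (H3). So at $\rho=0$, $\det\cM$ is $\Delta$ times a nonzero factor, and the weak points are the zeros of $\Delta$. The blocks required in (K2) are the continuations to $\rho>0$ of those found in Lemma \ref{l:inv}.

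For $\rho>0$, let $v\neq0$ be a solution of the frozen equation lying in the continued decaying subspaces at both ends. Splitting off the multiple of $\bar u'$ as in Step 1 gives a nonzero null vector of $\cM$. The converse holds as well. Thus $\det\cM$ vanishes exactly where the Evans function does.

Choose $e$ as in \eqref{factor}, so that near a weak point
\[
e\det\cM=\hat\lambda-i\tau_*(q,\hat\xi)+\rho\,\tilde\beta(q,\hat\zeta,\rho),
\]
with $\tilde\beta$ smooth. Along the branch \eqref{branch} the left side vanishes, and $\hat\lambda-i\tau_*=-\beta\rho+O(\rho^2)$. Hence $\tilde\beta=\beta$ at the weak point. By (D3), $\re(e\det\cM)\ge\hat\gamma+c\rho$ nearby. This is \eqref{K2}.

\emph{Step 4: absorption of the errors.} Put $J=\gamma^{1/2}\|mY_H\|+|mX|$. By \eqref{m},
\begin{equation}\label{J}
\e^{1/2}\|Y_H\|\lesssim\gamma^{-1}J,\qquad\e^{1/2}|X|\lesssim\gamma^{-1/2}J,\qquad|\varphi|\le\gamma^{-1}J .
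\end{equation}
Constant Lyapunov symmetrizers for $P^u$ and $P^s$, applied to \eqref{Y}, give
\begin{align*}
\|Y_u\|+\|Y_s\|&\lesssim\e^{1/2}|X|+\e\big(\|Y_H\|+\|f\|\big)\lesssim\gamma^{-1/2}J+\e\|f\|,\\
|Y_u(0)|&\lesssim\e^{1/2}\big(\|Y_H\|+\|f\|\big)+\e|X|\lesssim\gamma^{-1}J+\e^{1/2}\|f\| .
\end{align*}
In particular $|g|\lesssim\gamma^{-1}J+\e^{1/2}\|f\|$.

Write the first block of \eqref{Y} as $\D_xY_H=\Op(H+E_{HH})Y_H+f_H$. The only term of $f_H$ not yet estimated is $e^{-\theta x/\e}Y_H$. Write $Y_H(x)=Y_H(0)+\int_0^x\D_xY_H$, and use $\e|\zeta|\le m$ on the relevant frequencies. This gives
\[
\|e^{-\theta x/\e}Y_H\|\lesssim\e^{1/2}|X|+\e\|\D_xY_H\|
\lesssim\e^{1/2}|X|+\|mY_H\|+\e\|Y_H\|+\e\|f_H\| .
\]
Therefore $\|f_H\|\lesssim\|f\|+\gamma^{-1/2}J$. Proposition \ref{p:abs} yields
\[
J\lesssim\gamma^{-1/2}\|f\|+\gamma^{-1}J,
\]
so $J\lesssim\|f\|$ for large $\gamma$. Finally, by \eqref{J},
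\[
\|v\|\lesssim\|Y\|+\e^{1/2}|\Phi|+\e^{-1/2}|\varphi|\lesssim\e^{-1/2}\|f\| .
\]
This proves Lemma \ref{l:low}. \qed

\medskip
The argument also shows that the hypotheses are open with respect to the endstates and the slope, as used in Example \ref{ex}. Transversality is open, (D2) persists by \eqref{factor}, and (D3) by continuity. Condition (D1) persists at high frequencies by Lemma \ref{l:damp}, and at intermediate ones by continuity. At low frequencies it persists by Lemma \ref{l:MZ} away from the weak points, and by \eqref{K2} near them.

\subsection{The global estimate}

We return to spatial norms at fixed time, and to the true operator $L$ on the duct.

\begin{proposition}\label{p:glob}
Assume (H0)--(H3) and (D1)--(D3). There is $K_0$, independent of $M$, such that solutions of $Lv=f$ satisfy
\[
\sup_{[0,T]}\|v\|_1\le C\e^{-K_0}\Big(\|v(0)\|_1+\sup_{[0,T]}\|f\|_1\Big).
\]
\end{proposition}

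\begin{proof}
Consider first the causal solution of a model problem, with source compactly supported in time. Its $*$-norm is finite for $\gamma=C_1/\e$. Suppose it is finite for some $\gamma>\gamma_0$. Apply \eqref{loc} to $\omega_j(t)v$, where the $\omega_j$ are bounded, tend to $e^{\mu t}$, and satisfy $|\omega_j'|\le\mu\omega_j$. The commutator is absorbed if $\mu\ll\e^{1/2}$, so the norm is finite for $\gamma-\mu$. Thus \eqref{loc} holds for the causal solution with $\gamma=\gamma_0$.

Away from the front, take as model the operator with the layer removed. Its coefficients have bounded derivatives, so the symmetric $L^2$ estimate and Lemma \ref{l:damp} give the same bound.

Choose finitely many models and a step $h_0>0$ with the following property. On each interval $[t_1,t_1+h_0]$ there is a spatial partition of unity $\{\chi_i\}$ such that $L$ agrees with a model $L_i$ within a fixed distance $2c_0$ of $\operatorname{supp}\chi_i$. Shrinking $h_0$ does not change $c_0$.

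Suppose $v(t_1)=0$. Let $v_i$ be the causal solution of $L_iv_i=\chi_if$, with $f$ extended by zero outside the interval. Let $\vartheta_i$ be one within distance $c_0$ of $\operatorname{supp}\chi_i$ and zero beyond distance $2c_0$. Use the rough estimate, with $\e\phi$ a smoothed and truncated distance to $\operatorname{supp}\chi_i$. It bounds $[L,\vartheta_i]v_i$ by $e^{(C_1h_0-c)/\e}$ times the norm of $f$, where $c>0$ depends only on $c_0$. A second use of the rough estimate bounds $v-\sum\vartheta_iv_i$ by $e^{(2C_1h_0-c)/\e}$ times the norm of $f$. Fix $h_0<c/(2C_1)$. Then $v$ is bounded on the interval, in $L^2$ of time, with the loss of a fixed power of $\e$. Lemma \ref{l:damp} makes the bound pointwise in time, at the cost of another fixed power.

If $v(t_1)\ne0$, cut off the free solution after a time $\e$ and treat the commutator as a source. Iterating over the finitely many intervals proves the result. Their number does not depend on $M$.
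\end{proof}

\section{Nonlinear stability and instability}

For a solution $u$ of \eqref{sys}, the difference $w=u-u_a$ satisfies
\begin{equation}\label{nl}
Lw=-\cR+\mathcal Q(w),\qquad
\|\e\mathcal Q(w)\|_1\lesssim\|w\|_{2,\infty}\big(\|w\|_3+\|\e\cR\|_1\big),
\end{equation}
as long as $\|w\|_{2,\infty}$ is small. Here $\e\D_tw$ has been expressed by the equation. The bound also holds on balls of radius $\e$. By local well-posedness \cite{Ka}, the solution continues as long as $\|w\|_s$ is finite and $\|w\|_{2,\infty}$ is small. Under the latter condition, Lemma \ref{l:damp} keeps $\|w\|_s$ finite.

\subsection{Proof of Theorem \ref{t:stab}}

Let $\mathsf a(t)=\sup_{[0,t]}\|w\|_s$. Sobolev's inequality gives $\|w\|_{2,\infty}\lesssim\e^{-d/2}\mathsf a$. While this is small, the nonlinear form of \eqref{damp} gives $\mathsf a(t)\lesssim\e^N+\sup_{[0,t]}\|w\|_0$. Proposition \ref{p:glob} on $[0,t]$, with \eqref{nl}, then gives
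\[
\mathsf a\le C\e^{-K_0}\big(\e^N+\e^{-1-d/2}\mathsf a^2\big).
\]
Put $K=K_0+1+d$. If $N\ge2K$ and $\mathsf a\le\e^{N-K_0-1}$, the right side is at most $2C\e^{N-K_0}$, which is smaller for small $\e$. By continuous induction the solution exists on $[0,T]$, with $\mathsf a(T)\le\e^{N-K}$. In particular $w=O(\e)$ in $L^2\cap L^\infty$. The remaining statements follow from \eqref{ua} and $\psi^\e-\psi^0=O(\e)$. \qed

\subsection{Proof of Theorem \ref{t:inst}}

Apply Lemma \ref{l:damp} to the frozen operators and their modes. It shows that the pairs $(\lambda,\xi)$ for which $\lambda$ is an eigenvalue with $\re\lambda\ge0$ form a bounded set, uniformly along the front. So $\re\lambda$ attains a maximum $\sigma>0$ over the initial front. Let it be attained at $q_0=(0,y_0)$, by $(\lambda_0,\xi_0)$, with eigenfunction $\Omega(z)$. This function is smooth and decays exponentially. Take it real if $\xi_0=0$ and $\lambda_0$ is real.

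Let $\ul{v}_l$ be the supremum, over balls of radius $\e$, of $\e^{-d/2}$ times the local $\|\cdot\|_l$ norm. We claim that for each $\mu>0$, solutions of $Lv=f$ with $v(0)=0$ satisfy
\begin{equation}\label{up}
\ul{v(t)}_1\le C_\mu\sup_{t'\le t}e^{(\sigma+\mu)(t-t')/\e}\,\ul{\e f(t')}_1,\qquad0\le t\le\e^{1/2}.
\end{equation}
Indeed, for $\e\gamma\ge\sigma+\mu/2$ there are no low frequencies and no eigenvalues. So \eqref{hi} and \eqref{med} give $\|v\|_*\lesssim\|\e Lv\|_1$ for the models along the initial front, with $\delta$ depending on $\mu$. The energy estimate gives the same away from the front. As in Proposition \ref{p:glob}, the bound holds for causal solutions, and hence on $[0,t]$.

Apply it to $\chi_ie^\phi v$, where $\{\chi_i\}$ is a spatial partition of unity and $\phi$ is a smoothing of $-\mu'\operatorname{dist}(\cdot,P)/\e$. The commutators are $O(\e+\mu')\|e^\phi v\|_*$, and are absorbed for small $\mu'$. Lemma \ref{l:damp} makes the bound pointwise in time. Taking the supremum over the centers $P$ gives \eqref{up}.

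Put $\mathsf A(t)=\e^Ne^{\sigma t/\e}$, and define $t_\e$ by $\mathsf A(t_\e)=c_0$, with $c_0<1$ to be chosen. Let
\[
w_0=\e^N\vartheta\big(|y-y_0|/\e^{1/2}\big)\,\re\Big(e^{(\lambda_0t+i\xi_0\cdot(y-y_0))/\e}\,\Omega(x/\e)\Big).
\]
Then $\ul{w_0}_0\approx\ul{w_0}_s\approx\mathsf A$. For $t\le t_\e$, on the support of $w_0$, the coefficients of $\e L$ differ from the frozen ones by $O(\e^{1/2}+|x|)$. Hence $\ul{\e Lw_0}_1\lesssim\e^{1/2}\mathsf A$. Also $\ul{\e\cR}_s\lesssim\e\mathsf A$.

Take $w(0)=w_0(0)$, which has $\|w(0)\|_s\le\e^N$ for small $\e$. Suppose that $\ul{w}_s\le C_2\mathsf A$ up to some time $t\le t_\e$, with $C_2c_0$ small. Split $w-w_0$ by linearity according to its sources. For the sources $Lw_0$ and $\cR$ use \eqref{up} with $\mu=\sigma/(4N)$, noting that $e^{\mu t_\e/\e}\le\e^{-1/4}$. For $\mathcal Q(w)$ use \eqref{up} with $\mu=\sigma/2$. We obtain
\begin{equation}\label{err}
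\ul{w-w_0}_1\le C_N\e^{1/4}\mathsf A+CC_2^2\mathsf A^2,
\end{equation}
with $C$ independent of $N$ and $M$. The weighted nonlinear form of \eqref{damp} now gives
\[
\ul{w(t)}_s\le C_3\big(1+C_2^2c_0+o(1)\big)\mathsf A(t).
\]
Choose $C_2=4C_3$, and then $c_0$ small. The assumed bound is improved, so it holds up to $t_\e$. By \eqref{err}, after a further reduction of $c_0$,
\[
\|w(t_\e)\|_{L^\infty}\gtrsim\ul{w(t_\e)}_0\ge\tfrac12\ul{w_0(t_\e)}_0\gtrsim c_0 .
\]
Since $c_0$ does not depend on $N$, $M$ or $\e$, and $t_\e\le(N/\sigma)\,\e|\log\e|$, the proof is complete. \qed

\end{document}
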